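\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\ph}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}\newcommand{\om}{\omega}
\newcommand{\kk}{\mathsf k}\newcommand{\OO}{\mathcal O}
\newcommand{\bp}{\mathbf p}\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\sep}{sep}

\title{On large KAM tori for quasi-linear perturbations\\ of the sinh-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that most finite gap tori of the sinh-Gordon equation on the circle, of any dimension and any size, persist as linearly stable tori when the Lagrangian is changed by a small smooth term $\eps F(x,u,u_t,u_x)$. The perturbed equation is quasi-linear. No symmetry of $F$ is assumed, and the mass and the finite set of open gaps are arbitrary. As part of the proof we establish the Kolmogorov and Melnikov conditions for every finite gap family, up to the relation between the modes $j$ and $-j$.

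\tableofcontents

\section{Introduction}

We study perturbations of the sinh-Gordon equation with mass $m>0$,
\begin{equation}\label{shG}
u_{tt}-u_{xx}+m\sinh u=0,\qquad x\in\T=\R/2\pi\Z,\quad t\in\R,
\end{equation}
for real valued $u$. Given $F\in C^\infty(\T\times\R^3,\R)$, let
\[
\mathscr L=\tfrac12(u_t^2-u_x^2)-m\cosh u+\eps F(x,u,u_t,u_x).
\]
The Euler--Lagrange equation of $\mathscr L$ is the quasi-linear wave equation
\begin{equation}\label{pert}
u_{tt}-u_{xx}+m\sinh u+\eps\big(\partial_tF_{u_t}+\partial_xF_{u_x}-F_u\big)=0.
\end{equation}
Kappeler and Widmer \cite{KW} constructed normalized differentials on the spectral curves of \eqref{shG} as a step towards normal form coordinates. (After rescaling, their equation is the case $m=(2\pi)^{-2}$.) For KdV and the defocusing NLS equation, a principal use of such coordinates is to show that finite gap tori survive Hamiltonian perturbations \cite{KP,BKM1,BKM2}. Our purpose is to prove this for \eqref{pert}.

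To state the results we describe the finite gap solutions of \eqref{shG}. Let $n\ge1$ and let $\mathcal E$ be the set of $e\in\R^{2n}$ with $0<e_1<\dots<e_{2n}$. Denote by $\Sigma_e$ the compact Riemann surface of
\[
y^2=z\prod_{i=1}^{2n}(z-e_i),
\]
and put $\lm=\sqrt z$. The intervals $G_a=[e_{2a-1},e_{2a}]$ are the \emph{gaps}, and the components of $\R_{>0}\setminus\bigcup G_a$ are the \emph{bands}. Let $dp$ and $dq$ be the differentials on $\Sigma_e$ with zero periods around the gaps whose only singularities are $d\lm$ at $\infty$ and $d(1/\lm)$ at $0$, respectively. On the closed upper half plane set
\[
p=\int_0^zdp,\qquad q=\int_\infty^zdq,\qquad
\kk=\frac{\sqrt m}2(p-q),\qquad \mathsf w=\frac{\sqrt m}2(p+q).
\]
The real parts of these functions are constant on each gap. We define wave numbers, frequencies and heights by
\[
\kappa_a=\Re\kk|_{G_a},\qquad \om_a=\Re\mathsf w|_{G_a},\qquad h_a=\max_{G_a}\Im\kk .
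\]
The theta function formula \eqref{u} below gives a real analytic function $\mathsf u(\cdot\,;e)$ on $\T^n$ such that $\mathsf u(\ph+\kappa x+\om t;e)$ solves the sinh-Gordon equation for every $\ph\in\T^n$.

By Lemma \ref{diffeo}, $(\kappa,h)$ are global coordinates on $\mathcal E$, subject only to $\kappa_1<\dots<\kappa_n$ and $h_a>0$. Thus every finite set $S=\{\kappa_1<\dots<\kappa_n\}\subset\Z$ gives a family of invariant tori of \eqref{shG}, the \emph{$S$-gap tori}
\[
U_0(\ph,x;h)=\mathsf u(\ph+\kappa x;e(\kappa,h)),\qquad h\in\R^n_{>0},
\]
with frequency vector $\om(h)$. Their energy tends to infinity with $|h|$ (Remark \ref{energy}). Our main result is the following.

\begin{thm}\label{main}
Let $m>0$, let $S\subset\Z$ have $n\ge1$ elements, let $F\in C^\infty(\T\times\R^3,\R)$, and let $\Xi\subset\R^n_{>0}$ be compact. There are measurable sets $\Xi_\eps\subset\Xi$ with $|\Xi\setminus\Xi_\eps|\to0$ as $\eps\to0$, and functions $U_\eps(\cdot\,;h)\in C^\infty(\T^n\times\T,\R)$, $h\in\Xi_\eps$, with the following properties.
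\begin{enumerate}
\item[(i)] For every $\ph\in\T^n$, $u=U_\eps(\ph+\om(h)t,x;h)$ solves \eqref{pert}. The components of $\om(h)$ are rationally independent, and the Cauchy data of these solutions form an embedded $n$-torus in $H^1\times L^2$.
\item[(ii)] For every $r$, $\sup_{h\in\Xi_\eps}\|U_\eps(\cdot\,;h)-U_0(\cdot\,;h)\|_{C^r}\to0$ as $\eps\to0$.
\item[(iii)] The torus is linearly stable: the solutions $Y$ of \eqref{pert} linearized at $u$ satisfy
\[
\|(Y,Y_t)(t)\|_{H^1\times L^2}\le C(1+|t|)\,\|(Y,Y_t)(0)\|_{H^1\times L^2},
\]
and they are bounded in time for data in a subspace of codimension $n$.
\end{enumerate}
\end{thm}

\begin{rem}
The theorem covers in particular $u_{tt}-u_{xx}+m\sinh u=\eps f(x,u)$ and the string equation $u_{tt}-(1+\eps f(u_x))u_{xx}+m\sinh u=0$, for any smooth $f$. It makes no assertion about the sine-Gordon equation or about tori of infinite dimension.
\end{rem}

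Theorem \ref{main} rests on a nondegeneracy property of \eqref{shG}. For $j\in\Z\setminus S$ there is exactly one point in the bands at which $\kk=j$. The value $\Omega_j(h)$ of $\mathsf w$ at this point is the $j$th normal frequency of the torus.

\begin{thm}\label{nondeg}
For any $m>0$ and any $S$, the following holds for almost every $h\in\R^n_{>0}$. One has $\det(\partial\om/\partial h)\ne0$, and $k\cdot\om\notin\Z$ for $k\in\Z^n\setminus\{0\}$. Furthermore, for $k\in\Z^n$ and $j,l\notin S$,
\[
k\cdot\om+\Omega_j\ne0,\qquad k\cdot\om+\Omega_j+\Omega_l\ne0,
\]
and $k\cdot\om+\Omega_j-\Omega_l\ne0$ unless $k=0$ and $|j|=|l|$.
\end{thm}

\noindent{\em Comments:}
The proof of Theorem \ref{main} uses neither Birkhoff coordinates nor pseudodifferential calculus. In null coordinates, the linearization of \eqref{pert} is a wave operator with two constant speeds $c_\pm$ and a potential. The potential is large, but it is close to a finite gap one, for which squared eigenfunctions give a Floquet basis. One Newton iteration then corrects the torus, the null coordinates and the Floquet basis together.

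The main obstacle is that, without symmetry, nothing is known about $c_+/c_-$ as a function of $h$, beyond its being close to $-1$. Hence near resonances between high modes travelling in opposite directions cannot be removed by the usual transversality argument. We do not remove them. We show that each mode acquires at most one resonant partner during the whole iteration, and we keep the coupling between partners in the normal form. Partners have the same Krein signature, so stability is not affected.

The persistence of finite gap tori under semilinear perturbations goes back to Kuksin; see \cite{Ku,KP} for KdV and \cite{BKM1} for NLS. Semilinear perturbations of the sine-Gordon equation were studied by Bikbaev and Kuksin \cite{BiK} and, for small solutions with Dirichlet or Neumann conditions, by Bobenko and Kuksin \cite{BoK}; see also \cite{Ku}. Chierchia and You \cite{CY} treated the asymptotically double frequencies of semilinear periodic wave equations. For large tori and quasi-linear perturbations, the only earlier result known to us is that of Berti, Kappeler and Montalto \cite{BKM2} on KdV.

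Berti, Biasco and Procesi \cite{BBP} asked for a KAM theorem for quasi-linear Klein--Gordon equations. The linear reducibility problem was solved under parity and reversibility assumptions by Berti, Feola, Procesi and Terracina \cite{BFPT}. Very recently Xue \cite{X} constructed small standing waves for reversible quasi-linear equations with Dirichlet conditions, for almost every mass and without addressing stability. That work also corrects several defects in one iteration. Theorem \ref{main} concerns solutions of any size on the full periodic phase space.

We use several ideas from earlier work. Quasi-periodic null coordinates are due to Chatzikaleas and Smulevici \cite{CS}. Heights as parameters come from Marchenko and Ostrovskii \cite{MO}. Lemma \ref{diffeo} uses a counting of zeroes in the manner of Krichever \cite{Kr} and the log-H\"older argument of Craig and Simon \cite{CrS}. Small gap expansions are a standard test of nondegeneracy \cite{BoK,KP}; we combine them with a large gap limit in order to cover every mass. Retaining resonances is in the spirit of Eliasson \cite{E}, and analytic smoothing is Moser's device \cite{Mo}.

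\medskip
\noindent{\em Organisation:}
Section \ref{setup} reviews finite gap solutions, and Section \ref{freq} proves Theorem \ref{nondeg}. Section \ref{floq} constructs the Floquet basis and Section \ref{null} the null coordinates. Section \ref{small} sets up the iteration and treats the small divisors. Theorem \ref{main} is proved in Section \ref{proof}. Appendix \ref{app} contains an approximation lemma.

\section{Setup}\label{setup}

This section collects classical material (cf.\ \cite{McK,BBEIM}) in the normalization we need. On the upper half plane we take the principal branch of $\lm$ and the branch $y\sim z^{n+1/2}$.

One has $dp=P(z)dz/2y$, where $P$ is real and monic of degree $n$. By the period conditions, $P$ has one zero inside each gap. Hence $p$ is real with $p'>0$ on the bands, $\Im p>0$ inside the gaps, and $\Re p=0$ on $\R_{<0}$. In particular $p=\lm+O(1/\lm)$ at $\infty$. As a function of $\lm$, $p$ extends by reflection to the upper half plane, and Cauchy's formula gives
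\begin{equation}\label{cauchy}
p(\lm^2)=\lm+\frac1\pi\int_0^\infty\Im p(t^2)\Big(\frac1{t-\lm}-\frac1{t+\lm}\Big)dt .
\end{equation}
Thus $\Im p\ge\Im\lm$, and $dp/d\lm\ge1$ on the bands. Statements about $q$ follow by \emph{reciprocity}: $q(z)=\overline{p^\vee(1/\bar z)}$, where $p^\vee$ belongs to the branch points $1/e_i$. Put $\alpha_a=2\Re p|_{G_a}$ and $\beta_a=2\Re q|_{G_a}$. Then $0<\alpha_1<\dots<\alpha_n$ and $\beta_1>\dots>\beta_n>0$. Along the bands $\kk$ increases from $-\infty$ to $\infty$, $\mathsf w+\kk$ increases, and $\mathsf w-\kk$ decreases. With the convention $\Omega_{\kappa_a}=\om_a$, it follows that
\begin{equation}\label{lip}
|\Omega_j-\Omega_l|\le|j-l|,\qquad j,l\in\Z .
\end{equation}

Choose a canonical homology basis as follows. The cycle $\mathfrak a_a$ lies over $G_a$. The cycle $\mathfrak b_a$ runs from $\R_{<0}$ to $G_a$ in the upper half plane and returns in the lower one, without crossing the bands. The $\mathfrak b$-periods of $dp$ and $dq$ are $\alpha$ and $\beta$. The function $\lm$ changes sign along each $\mathfrak b_a$ and is unchanged along each $\mathfrak a_a$.

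Let $\upsilon$ be the vector of holomorphic differentials normalized by $\oint_{\mathfrak a_a}\upsilon_b=2\pi\delta_{ab}$. It is real on the gaps and on $\R_{<0}$, and imaginary on the bands. Hence its matrix $\mathsf B$ of $\mathfrak b$-periods is imaginary. By Cauchy's theorem, the Abel map $\mathsf A(z)=\int_\infty^z\upsilon$ satisfies $\mathsf A(0)\equiv\Delta:=(\pi,\dots,\pi)$ modulo $2\pi\Z^n$. Define
\begin{equation}\label{u}
\theta(\zeta)=\sum_{k\in\Z^n}e^{\frac i2k\cdot\mathsf Bk+ik\cdot\zeta},\qquad
\mathsf u(\zeta)=2\log\frac{\theta(\zeta+\Delta)}{\theta(\zeta)} .
\end{equation}
By Poisson summation, $\theta>0$ on $\R^n$.

We use two standard facts on Jacobians (cf.\ \cite{Mu,BBEIM}). First, if $\theta(\zeta)\ne0$, the zeroes of $\theta(\mathsf A(\cdot)+\zeta)$ form a nonspecial divisor of degree $n$, so a meromorphic function with poles bounded by this divisor is constant. Second, the theta divisor is irreducible and is preserved by no nonzero translation. It is therefore the polar divisor of $e^{\mathsf u/2}$, and consequently
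\begin{equation}\label{noperiod}
\mathsf u(\cdot+\zeta_0)=\mathsf u,\quad\zeta_0\in\R^n\quad\Longrightarrow\quad\zeta_0\in2\pi\Z^n .
\end{equation}
In particular the $n$ partial derivatives of $\mathsf u$ are linearly independent.

Let $t_\pm=\frac{\sqrt m}4(t\pm x)$, $\partial_\pm=\partial/\partial t_\pm$, and $\zeta=\ph+t_+\alpha+t_-\beta=\ph+\kappa x+\om t$. Put $u=\mathsf u(\zeta)$ and
\[
\psi_1=e^{i(t_+p+t_-q)}\frac{\theta(\mathsf A+\zeta)}{\theta(\zeta)},\qquad
\psi_2=e^{i(t_+p+t_-q)}\frac{\theta(\mathsf A+\zeta+\Delta)}{\theta(\zeta+\Delta)} .
\]

\begin{lem}\label{lax}
The function $u$ solves the sinh-Gordon equation, and
\[
Y=\psi_1\psi_2=e^{i(\kk x+\mathsf wt)}H(\zeta),\qquad
H(\zeta)=\frac{\theta(\mathsf A+\zeta)\,\theta(\mathsf A+\zeta+\Delta)}{\theta(\zeta)\,\theta(\zeta+\Delta)},
\]
solves $Y_{tt}-Y_{xx}+m\cosh(u)Y=0$. If $z$ lies in a band, the mean of $\Im(\bar YY_t)$ over $\ph$ is positive.
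\end{lem}

\begin{proof}
We claim that
\begin{equation}\label{laxeq}
\begin{aligned}
\partial_+\psi_1&=\tfrac12(\partial_+u)\psi_1+i\lm\psi_2,&\qquad \partial_-\psi_1&=i\lm^{-1}e^{u}\psi_2,\\
\partial_+\psi_2&=-\tfrac12(\partial_+u)\psi_2+i\lm\psi_1,& \partial_-\psi_2&=i\lm^{-1}e^{-u}\psi_1 .
\end{aligned}
\end{equation}
The multipliers of $\psi_1$ along the cycles are independent of $t_\pm$ and agree with those of $\lm^{\pm1}\psi_2$. So in either equation of the first row, the difference of the two sides divided by $\psi_1$ is meromorphic on $\Sigma_e$. The theta quotients in $\psi_1,\psi_2$ equal $1,1$ at $\infty$ and $e^{u/2},e^{-u/2}$ at $0$. Hence both meromorphic functions are regular at $0$ and $\infty$, and are therefore constant. The first vanishes at $0$ and the second at $\infty$. The second row follows on replacing $\ph$ by $\ph+\Delta$.

Cross differentiation gives $\partial_+\partial_-u+4\sinh u=0$. Moreover
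\[
\partial_+Y=i\lm(\psi_1^2+\psi_2^2),\qquad \partial_-Y=i\lm^{-1}(e^{-u}\psi_1^2+e^u\psi_2^2),\qquad\partial_+\partial_-Y=-4\cosh(u)Y .
\]
Since $\partial_t^2-\partial_x^2=\frac m4\partial_+\partial_-$, both equations follow.

For $\lm>0$ these formulas show that $\Im(\bar YY_t)$ is the product of $\mathcal W=\Re(\psi_1\bar\psi_2)$ with a positive definite form in $\psi=(\psi_1,\psi_2)$. For $\Im z>0$, \eqref{laxeq} gives $\partial_+\mathcal W=-\Im\lm\,|\psi|^2$, and $\psi\to0$ as $t_+\to\infty$. Hence $\mathcal W\ge0$. Averaging over $\ph$ gives $2\Im p\int\mathcal W\,d\ph=\Im\lm\int|\psi|^2d\ph$. Letting $z$ tend to a band we obtain $\mathcal W\ge0$ and $2\frac{dp}{d\lm}\int\mathcal W\,d\ph=\int|\psi|^2d\ph>0$.
\end{proof}

\begin{rem}\label{energy}
Let $\kappa\in\Z^n$ and $z\in G_a$. Then $e^{x\Im\kk/2}|\psi|$ is periodic in $x$. If $\lm\ge1$, \eqref{laxeq} gives $|\partial_x\log|\psi||\le C(|u_t|+|u_x|+\cosh u)$. If $\lm\le1$, the same holds for $(e^{-u/2}\psi_1,e^{u/2}\psi_2)$. Hence $h_a\le C\int_\T(u_t^2+u_x^2+\cosh u)dx$.
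\end{rem}

\section{Frequencies}\label{freq}

Here we parametrize the finite gap tori, study their frequencies for large and for small heights, and prove Theorem \ref{nondeg}.

The function $\Im\kk$ has a critical point $z_a$ inside each gap. It has a further one, $-z_0$, on $\R_{<0}$, because it tends to $+\infty$ at both ends of this half line. Thus
\begin{equation}\label{dk}
d\kk=\frac{\sqrt m}4\,(z+z_0)\prod_{a=1}^n(z-z_a)\,\frac{dz}{zy},\qquad z_0z_1\cdots z_n=\sqrt{e_1\cdots e_{2n}},
\end{equation}
where the second identity comes from the singularity at $0$.

\begin{lem}\label{diffeo}
The map $e\mapsto(\kappa,h)$ is a real analytic diffeomorphism of $\mathcal E$ onto $\{\kappa_1<\dots<\kappa_n\}\times\R^n_{>0}$. If $\kappa$ stays in a compact subset of its range and $h$ is bounded, then the gaps stay in a compact subset of $\R_{>0}$, their mutual distances are bounded below, and $|G_a|$ is comparable to $h_a$.
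\end{lem}

\begin{proof}
The map is analytic, since the $z_a$ are simple zeroes in \eqref{dk}. Let a dot denote a variation of $e$, at fixed $z$, with $\dot\kappa=\dot h=0$. The periods of $d\dot\kk$ vanish, so $\dot\kk$ is a meromorphic function on $\Sigma_e$. It vanishes at $0$ and $\infty$ and is odd under $y\mapsto-y$. Its only possible poles are simple ones at the $e_i$, with coefficients that are nonzero multiples of $\dot e_i$. It also vanishes at the $2n$ points over $z_1,\dots,z_n$. Having more zeroes than poles, it vanishes identically, and $\dot e=0$. So the map is a local diffeomorphism. The second assertion of the lemma implies that it is proper, hence a covering. As $\mathcal E$ is connected and the target is convex, only the second assertion remains to be proved.

Regard $\kk$ as a function of $\lm$, and let $\kk_0=\frac{\sqrt m}2(\lm-1/\lm)$. The function $f=\kk-\kk_0$ is bounded and holomorphic on the upper half plane and continuous on its closure. It is imaginary on the imaginary axis, and $0\le\Im f\le|h|$. For $t>0$ we have $\Re f(it)^2\le0$, so the Poisson integral of $(\Re f)^2$ at $it$ is at most $|h|^2$. Therefore each of $[t/2,t]$ and $[t,2t]$ contains a point where $|\Re f|\le C|h|$. As $\Re\kk$ is monotone,
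\[
\kk_0(t/2)-C|h|\le\Re\kk(t)\le\kk_0(2t)+C|h| .
\]
This confines the gaps to a compact subset of $\R_{>0}$.

Consequently $(\Re f)'\ge-C$ on $\R$: it is nonnegative on the bands and equals $-\kk_0'$ on the gaps. Let $(t,t+d)$ be the band between $G_a$ and $G_{a+1}$ in the variable $\lm$. On it $\Re f$ grows by at least $\kappa_{a+1}-\kappa_a-Cd$. Now $\partial_r\Im f(t+ir)$ is the Poisson integral of $(\Re f)'$. If $d$ is small, it is therefore at least $c/r-C$ for $r\ge d$, with $c>0$. Integration over $d\le r\le1$ gives $c\log(1/d)\le|h|+C$, so $d$ is bounded below.

Finally, by \eqref{dk}, $|d\kk/dz|$ is now comparable on $G_a$ to $|z-z_a|\,|(z-e_{2a-1})(z-e_{2a})|^{-1/2}$. Hence $2h_a=\int_{G_a}|d\kk|$ is comparable to $|G_a|$.
\end{proof}

From now on $S$, and hence $\kappa$, is fixed.

\begin{lem}\label{large}
The function $\om$ is unbounded on $\R^n_{>0}$.
\end{lem}

\begin{proof}
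Let $T(z)=\prod_{a<n}(z-\sqrt{e_{2a}e_{2a+1}})$. Then $T/y$ is real on the bands, equals $-i|T/y|$ on all gaps, and equals $i|T/y|$ on $\R_{<0}$. Apply Cauchy's theorem in the upper half plane to $pT/y\sim1/z$ and to $T/y\sim z^{-3/2}$. Taking imaginary parts gives
\[
2\pi=\sum_a\alpha_a\int_{G_a}\Big|\frac Ty\Big|\,dz\le\alpha_n\int_{-\infty}^0\Big|\frac Ty\Big|\,dz
\le\alpha_n\int_0^\infty\frac{dr}{\sqrt{r(r+e_1)(r+e_{2n})}}\le\frac{C\alpha_n}{\sqrt{e_{2n}}}\log\frac{2e_{2n}}{e_1}.
\]
Suppose that $\om$ is bounded. Then so are $\alpha$ and $\beta$. This inequality and its reciprocal counterpart give $e_{2n}^{1/2}+e_1^{-1/2}\le C\log(2e_{2n}/e_1)$. So the gaps stay in a compact subset of a fixed open annulus centered at $0$. The even extension of $\Im\kk$ to $\C\setminus\{0\}$ vanishes on the closed bands and is harmonic elsewhere. By \eqref{dk} it is uniformly bounded on the boundary of the annulus. The maximum principle then bounds $h$, contrary to Lemma \ref{diffeo}.
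\end{proof}

\begin{lem}\label{smallgap}
Let $\mu_a=h_a^2/(\kappa_a^2+m)$. For fixed $j\notin S$, as $h\to0$,
\[
\om_a^2=\kappa_a^2+m\Big(1+\sum_b\mu_b-\frac{\mu_a}2\Big)+o(|\mu|),\qquad
\Omega_j^2=j^2+m\Big(1+\sum_b\mu_b\Big)+o(|\mu|).
\]
\end{lem}

\begin{proof}
Let $[\lm_a-r_a,\lm_a+r_a]$ be the $a$th gap in the variable $\lm$. By Lemma \ref{diffeo} the gaps shrink and stay apart. On the $a$th gap,
\[
dp/d\lm=(1+o(1))(\lm-\lm_a^*)\big((\lm-\lm_a)^2-r_a^2\big)^{-1/2}
\]
for some $\lm_a^*$ in that gap. The period condition gives $\lm_a^*-\lm_a=o(r_a)$. Hence $\Im p=(r_a^2-(\lm-\lm_a)^2)^{1/2}+o(r_a)$. By reciprocity and \eqref{cauchy}, $h_a\sim\kk_0'(\lm_a)r_a$ and $\kk_0(\lm_a)\to\kappa_a$. Therefore $r_a^2/\lm_a^2\sim\mu_a$. Away from the gaps, \eqref{cauchy} gives, up to $o(|\mu|)$,
\[
p=\lm\Big(1+\sum_b\frac{\mu_b\lm_b^2}{\lm_b^2-\lm^2}\Big),\qquad
q=\frac1\lm\Big(1-\sum_b\frac{\mu_b\lm^2}{\lm_b^2-\lm^2}\Big).
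\]
Since $\mathsf w^2-\kk^2=mpq$, the formula for $\Omega_j$ follows.

To compute $\alpha_a/2$, average the real part of \eqref{cauchy} against the arcsine law of the $a$th gap. The Hilbert transform of this law vanishes inside the gap. So $\alpha_a/2$ is given by the above expression for $p$ at $\lm_a$, with the term $b=a$ replaced by $-\mu_a/4$. The same holds for $\beta_a/2$, except that the center of the gap in the variable $1/\lm$ is $\lm_a^{-1}(1+\mu_a+o(\mu_a))$. Hence $\alpha_a\beta_a/4=1+\mu_a/2+\sum_{b\ne a}\mu_b+o(|\mu|)$. It remains to note that $\om_a^2-\kappa_a^2=m\alpha_a\beta_a/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
The conditions concern countably many real analytic functions on $\R^n_{>0}$, so it suffices to show that none of them vanishes identically. Put $\om_a^0=\sqrt{\kappa_a^2+m}$ and $\Omega_j^0=\sqrt{j^2+m}$.

The matrix $(1-\delta_{ab}/2)$ is invertible. By Lemma \ref{smallgap}, the maps $\mu\mapsto(\om(t\mu)-\om^0)/t$ thus converge locally uniformly, as $t\downarrow0$, to an invertible linear map. By Brouwer degree the image of $\om$ has interior points. By Sard's theorem $\det(\partial\om/\partial h)\not\equiv0$. In particular $k\cdot\om$ is not constant for $k\ne0$.

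Now suppose that $k\cdot\om+\sum_j\ell_j\Omega_j\equiv0$, where $\sum|\ell_j|\le2$. By \eqref{lip} and Lemma \ref{large},
\begin{equation}\label{number}
\textstyle\sum_ak_a+\sum_j\ell_j=0 .
\end{equation}
The coefficient of $\mu_b$ in Lemma \ref{smallgap} gives $k_b/(2\om_b^0)=\sum_ak_a/\om_a^0+\sum_j\ell_j/\Omega_j^0$ for every $b$. Thus $k=t\om^0$, where $(n-\frac12)t=-\sum\ell_j/\Omega_j^0$. The constant term gives $t\sum(\om_a^0)^2=-\sum\ell_j\Omega_j^0$. Multiplying these identities yields
\begin{equation}\label{arith}
(2n-1)\sum_ak_a^2=2\Big(\sum_j\ell_j\Omega_j^0\Big)\Big(\sum_j\ell_j/\Omega_j^0\Big).
\end{equation}
For a single frequency $\Omega_j$ the right side is $2$, which is impossible in integers. For $\Omega_j-\Omega_l$ it is nonpositive, so $k=0$ and $|j|=|l|$. For $\Omega_j+\Omega_l$ it is at least $8$, and all $k_a$ are negative. By \eqref{number} we then have $n=1$, $k=-2$, or $n=2$, $k=(-1,-1)$. The left side of \eqref{arith} is $4$ or $6$, a contradiction.
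\end{proof}

\section{Floquet solutions}\label{floq}

In this section we write wave operators as first order systems and reduce the linearization at a finite gap torus to constant coefficients.

Let $D=\om\cdot\partial_\ph$, $\Lambda=\sqrt{1-\partial_x^2}$ and $\langle j\rangle=\sqrt{1+j^2}$. Given constants $c_\pm=b\pm c$ near $\pm1$ and a real function $V$ on $\T^{n+1}$, put
\[
D_\pm=D+c_\pm\partial_x,\qquad\mathcal L_*=D_+D_-+V .
\]
For scalar functions $Y$ and pairs $w=(w^+,w^-)$ define
\[
(\mathsf ZY)^\sigma=\frac{\Lambda^{1/2}Y-i\sigma c^{-1}\Lambda^{-1/2}(D+b\partial_x)Y}{\sqrt2},\qquad
\mathsf Pw=\frac{\Lambda^{-1/2}(w^++w^-)}{\sqrt2},\qquad(\Gamma w)^\sigma=\sigma w^\sigma,
\]
\[
L=c\Gamma\Lambda+ib\partial_x,\qquad\mathcal K=iD+L+c^{-1}\Gamma\mathsf P^*(V-c^2)\mathsf P .
\]
The operator $\Gamma\mathcal K$ is symmetric on $L^2(\T^{n+1},\C^2)$, and
\begin{equation}\label{inter}
\mathsf{PZ}=1,\qquad\mathcal K\mathsf Z=c^{-1}\Gamma\mathsf P^*\mathcal L_*,\qquad\mathcal L_*\mathsf P=c\,\mathsf Z^*\Gamma\mathcal K .
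\end{equation}
The first two identities are direct computations and the third is the adjoint of the second. When operators act on functions of $(t,\ph,x)$, we read $D$ as $\partial_t+\om\cdot\partial_\ph$; the identities remain valid. For complex $\om$, adjoints and complex conjugates are continued holomorphically, as in $M^*(\om)=M(\bar\om)^*$.

A \emph{site} $\bp=(k,\sigma,j)\in\Z^n\times\{\pm\}\times\Z$ labels the coefficient of $e^{i(k\cdot\ph+jx)}$ in $w^\sigma$. The site, or the mode $(\sigma,j)$, is \emph{tangential} if $\sigma j\in S$ and \emph{normal} otherwise. We put $|\bp-\bp'|=|k-k'|+|j-j'|$, with $|k|$ the $\ell^1$ norm. A family $R(\ph)$ of operators in $x$ is a matrix $R_{\bp\bp'}$ invariant under translations in $k$. Define
\[
\|R\|_\rho=\sum_{\sigma,\sigma'}\sum_{k,d}e^{\rho(|k|+|d|)}\sup_{j-j'=d}\langle j\rangle^{1/2}\langle j'\rangle^{1/2}\,|R_{(k,\sigma,j),(0,\sigma',j')}| .
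\]
This norm is submultiplicative and invariant under adjoints. It bounds the action of $R$ in the norm $\sum e^{\rho(|k|+|j|)}|w_\bp|$. If it is finite, $R(\ph)$ maps $H^{-1/2}$ boundedly to $H^{1/2}$.

Fix a point $h_*$ at which the conclusions of Theorem \ref{nondeg} hold. Near $\om_*=\om(h_*)$ we use $\om$ as the parameter. Let $\mathcal K_0$ and $L_0$ correspond to $c_\pm=\pm1$ and $V=m\cosh U_0$.

\begin{prop}\label{frame}
There are $\rho_*>0$ and families $M_0,N_0$, holomorphic in $\om$ near $\om_*$, with
\[
\|M_0-1\|_{\rho_*}+\|N_0\|_{\rho_*}\le C,\qquad M_0^{-1}=\Gamma M_0^*\Gamma,\qquad M_0^{-1}\mathcal K_0M_0=iD+L_0+N_0 .
\]
The operator $L_0+N_0$ is independent of $\ph$. It is the direct sum of a matrix on the $2n$ tangential modes and of the numbers $\sigma\Omega_{\sigma j}$ on the normal modes. If
\[
M_0^{-1}\mathsf Z(t\partial_{\ph_a}U_0+\partial_{\om_a}U_0)=tv_a+v_a',
\]
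then the $v_a,v_a'$ are independent of $\ph$ and form a basis of the span of the tangential modes.
\end{prop}

\begin{proof}
For $j\notin S$ let $Y_j=e^{i(jx+\Omega_jt)}H_j(\ph+\kappa x)$, where $H_j$ is the function $H$ of Lemma \ref{lax} at $\kk=j$. The functions $Y_j$, $\bar Y_j$ and $t\partial_{\ph_a}U_0+\partial_{\om_a}U_0$ are annihilated by $\mathcal L_*$. Write their images under $\mathsf Z$ as $e^{i\Omega_jt}w_{+,j}$, $e^{-i\Omega_jt}w_{-,-j}$ and $tw_a+w_a'$. By \eqref{inter},
\begin{equation}\label{eig}
\mathcal K_0w_{\sigma,j}=\sigma\Omega_{\sigma j}w_{\sigma,j},\qquad\mathcal K_0w_a=0,\qquad\mathcal K_0w_a'=-iw_a .
\end{equation}
Let $M_1(\ph)$ have the normal columns $w_{\sigma,j}/\sqrt{2\langle j\rangle}$ and the tangential columns $w_a,w_a'$.

\emph{Asymptotics.} The function $1/\kk$ is a local coordinate on $\Sigma_e$ at $\infty$ and at $0$, depending holomorphically on $e$. At $\infty$ one has $\mathsf A=0$ and $\mathsf w-\kk=0$. At $0$ one has $\mathsf A\equiv\Delta$ and $\mathsf w+\kk=0$. Hence
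\begin{equation}\label{asym}
\Omega_j=|j|+O(\langle j\rangle^{-1}),\qquad H_j=1+O(\langle j\rangle^{-1}),
\end{equation}
uniformly on a complex strip around $\T^n$ and a complex neighborhood of $\om_*$. The nonzero entries of the column $(+,j)$ lie at the sites $(k,\sigma,l)$ with $l=j+k\cdot\kappa$. They equal
\[
\frac{\langle l\rangle+\sigma(\Omega_j+k\cdot\om)}{2\langle l\rangle^{1/2}\langle j\rangle^{1/2}}\,\widehat H_j(k).
\]
The columns $(-,-j)$ are analogous, and the tangential ones are analytic. So $\|M_1-1\|_{\rho_*}\le C$ for small $\rho_*$.

\emph{Gram matrix.} Let $[w,w']=\frac1{2\pi}\int_\T\Gamma w\cdot\overline{w'}\,dx$, a function of $\ph$. Then
\[
iD[w,w']=[\mathcal K_0w,w']-[w,\mathcal K_0w'] .
\]
Let $\om$ satisfy the conclusions of Theorem \ref{nondeg}. Inserting \eqref{eig} and taking Fourier coefficients shows that all brackets of columns are constant and that $[w_a,w_b]=0$. It also shows that $w_{\sigma,j}$ is orthogonal to all other columns, except possibly $w_{\sigma,-j}$. But $w_{\sigma,j}$ is $e^{ijx}$ times a function of $\ph+\kappa x$. So for $j\ne0$ this last bracket has mean zero and vanishes too. By continuity these statements hold for all $\om$ near $\om_*$.

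Since $[\mathsf ZY,\mathsf ZY]=\frac1\pi\int\Im(\bar YDY)dx$, Lemma \ref{lax} gives $\sigma[w_{\sigma,j},w_{\sigma,j}]>0$. By \eqref{asym}, this number is $2\langle j\rangle+O(1)$. After multiplying the normal columns by holomorphic factors $1+O(\langle j\rangle^{-1})$, we may thus assume that their Gram matrix is $\Gamma$.

\emph{Completeness.} Let $\om=\om_*$ and suppose that $\sum(\xi_aw_a+\xi_a'w_a')$ vanishes at some $\ph$. Then the solution
\[
\textstyle\sum_a\big((\xi_a+t\xi_a')\partial_{\ph_a}U_0+\xi_a'\partial_{\om_a}U_0\big)(\ph+\om t,x)
\]
of the linearized equation has zero Cauchy data, so it vanishes. The orbit $\ph+\om t$ is dense as $t\to\infty$. Hence \eqref{noperiod} gives first $\xi'=0$ and then $\xi=0$. Together with the orthogonality relations, this shows that $M_1(\ph)$ is injective on $L^2$. It differs from the identity by a compact operator, so it is invertible.

The Gram matrix $\mathsf G$ of the tangential columns is therefore nondegenerate. Its signature is $(n,n)$, because $[w_a,w_b]=0$. After a constant change of these columns, $\mathsf G(\om_*)=\Gamma$. Multiplying them on the right by $(\Gamma\mathsf G(\om))^{-1/2}$ makes their Gram matrix equal to $\Gamma$ for all nearby $\om$. This defines $M_0$. The remaining claims follow from \eqref{eig} and \eqref{asym}.
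\end{proof}

\section{Null coordinates}\label{null}

We now bring the linearization of \eqref{pert} to the form $\mathcal L_*$, up to an error which the iteration will remove.

For $U=U(\ph,x)$ let $E(U)$ be the left side of \eqref{pert} with $D$ in place of $\partial_t$. Since $\int_{\T^{n+1}}\mathscr L$ is invariant under translations in $\ph$,
\begin{equation}\label{noether}
\int_{\T^{n+1}}E(U)\,\partial_{\ph_a}U=0 .
\end{equation}
The linearization $\mathcal L$ of $E$ at $U$ is the symmetric operator with quadratic form
\begin{equation}\label{form}
\int Y\mathcal LY=\int-g\,(DY+a_+Y_x)(DY+a_-Y_x)+V_0Y^2 .
\end{equation}
Here $g=\mathscr L_{u_tu_t}$ and $V_0=D\mathscr L_{uu_t}+\partial_x\mathscr L_{uu_x}-\mathscr L_{uu}$. The characteristic speeds $a_\pm=\pm1+O(\eps)$ are determined by $g(a_++a_-)=2\mathscr L_{u_tu_x}$ and $ga_+a_-=\mathscr L_{u_xu_x}$.

Let $c_\pm$ be close to $\pm1$, and let $\chi_\pm$ be smooth functions on $\T^{n+1}$, small in $C^1$. Define
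\[
\tilde a_\pm=\frac{c_\pm-D\chi_\pm}{1+\partial_x\chi_\pm},\qquad X_\pm=D+\tilde a_\pm\partial_x .
\]
Let $\tilde{\mathcal L}$ be given by \eqref{form} with $\tilde a_\pm$ in place of $a_\pm$. Determine $\tau$ and $\xi$ by $\xi-c_\pm\tau=\chi_\pm$, and put
\[
\Phi(\ph,x)=(\ph+\om\tau,\,x+\xi),\qquad g_\pm=1+X_\pm\tau,\qquad
W=\Big(\frac{gg_+g_-}{\det d\Phi}\Big)^{1/2}\circ\Phi^{-1},\qquad\mathsf Tf=\frac fW\circ\Phi .
\]
The transpose of $\mathsf T$ is $\mathsf T^tf=W^{-1}(f/\det d\Phi)\circ\Phi^{-1}$.

\begin{lem}\label{conformal}
One has $X_\pm(f\circ\Phi)=g_\pm\cdot(D_\pm f)\circ\Phi$, and
\begin{equation}\label{V}
\mathsf T^t\tilde{\mathcal L}\mathsf T=D_+D_-+V,\qquad V=\frac{V_0}{gg_+g_-}\circ\Phi^{-1}-\frac{D_+D_-W}W .
\end{equation}
The same holds for functions of $(t,\ph,x)$ if $\Phi$ is extended by $t\mapsto t+\tau$.
\end{lem}

\begin{proof}
By definition $X_\pm\chi_\pm=c_\pm-\tilde a_\pm$, so $\tilde a_\pm+X_\pm\xi=c_\pm g_\pm$. The first identity is now the chain rule. For $Y=\mathsf Tf$, a change of variables and an integration by parts give
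\[
\int g\,X_+Y\,X_-Y=\int W^2D_+\frac fW\,D_-\frac fW=\int D_+f\,D_-f+\frac{D_+D_-W}Wf^2 .
\]
This yields \eqref{V}. The extended map has the same Jacobian, so the computation also applies to test functions on $\R\times\T^{n+1}$.
\end{proof}

\section{Small divisors}\label{small}

In this section we formulate the inductive hypotheses and select the parameters for one step of the iteration.

We work in a small cube $Q_*$ around $\om_*$. We may cut off $F$ outside a bounded neighborhood of the range of $(x,U_0,DU_0,\partial_xU_0)$. Let $\iota>0$ be a small number depending only on $n$, to be fixed in Section \ref{proof}. With $\rho(\cdot)$ from Lemma \ref{smooth}, put
\[
\delta_0=|\eps|^{1/2},\quad\delta_{\nu+1}=\delta_\nu^{7/4},\quad s_\nu=\delta_\nu^\iota,\quad\eta_\nu=s_\nu^{17/10},\quad\rho_\nu=\rho(\delta_\nu),\quad K_\nu=\rho_\nu^{-2}.
\]
At level $\nu$ we replace $F$ by the entire function $F_{\delta_\nu}$ of that lemma. We drop the index $\nu$ and mark level $\nu+1$ by a hat. Throughout, $\eps\ne0$ is small, and constants $C$ are independent of $\eps$, $\nu$ and the cubes $Q$ below. Any fixed power of $K$ or $\hat K$ is $s^{-o(1)}$ as $\eps\to0$, uniformly in $\nu$.

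Fix $C_\om\ge1$ with $|k\cdot\om|\le C_\om|k|$ near $\om_*$. Two normal sites $(k,\sigma,j)$ and $(k',\sigma',j')$ are called \emph{opposite} if
\[
\sigma=\sigma',\qquad jj'<0,\qquad4C_\om|k-k'|\le|j-j'| .
\]
We use partitions of the set of sites, invariant under translations in $k$, into \emph{clusters} of three kinds:
\begin{itemize}
\item the sets $T_k$ of the $2n$ tangential sites with a given $k$;
\item \emph{singletons}, consisting of one normal site;
\item \emph{pairs}, consisting of two opposite sites.
\end{itemize}
The diameter $\ell(B)$ of a pair is at least $|j|+|j'|\ge2$. The distance between two clusters is denoted by $d(B,B')$.

Suppose that $\mathcal N=iD+L+N$ is block diagonal with blocks $\mathcal N_B$. Put $H_B=\mathcal N_B$ for singletons and pairs, and $H_{T_k}=-k\cdot\om$. Let $\sep(B,B')$ be the distance between the spectra of $H_B$ and $H_{B'}$. If $\om$ and $c_\pm$ are real and $\Gamma N$ is Hermitian, then every $H_B$ is Hermitian, because $\sigma$ is constant on a pair.

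\begin{defn}
Let $Q\subset Q_*$ be a cube of side $s$. A \emph{state} of level $\nu$ on $Q$ consists of a partition and of data $(U,\chi_\pm,c_\pm,M,N)$ that are holomorphic in $\om$ on the complex $s$-neighborhood of $Q$. The functions $U,\chi_\pm$ are holomorphic on the strip of width $4\rho$ around $\T^{n+1}$. For real arguments $U,\chi_\pm,c_\pm$ are real, $M^{-1}=\Gamma M^*\Gamma$, and $\Gamma N$ is Hermitian and block diagonal. In addition we require:
\begin{enumerate}
\item[(S1)] $U-U_0$, $\chi_\pm$, $c_\pm\mp1$ and their derivatives in $(\ph,x,\om)$ of order at most $6$ are bounded by $\sum_{i<\nu}\delta_i^{2/3}$. So are $M-M_0$, $N-N_0$ and $\partial_\om(N-N_0)$ in the norm $\|\cdot\|_\rho$.
\item[(S2)] $E=E(U)$ and $a_\pm-\tilde a_\pm$ are bounded by $\delta$. With $\mathcal K$ defined by the potential \eqref{V}, the remainder $R=M^{-1}\mathcal KM-\mathcal N$ satisfies $\|R\|_\rho\le\delta$.
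\item[(S3)] $|k\cdot\om+c_\pm j|\ge s^{3/5}$ on $Q$ for $0<|k|+|j|\le K^2$.
\item[(S4)] Every pair $B$ has $\ell(B)\le K$. On $Q$, $\sep(B,B')\ge\eta$ for every cluster $B'\ne B$ with $d(B,B')\le C_1\ell(B)$.
\end{enumerate}
\end{defn}

The sum in (S1) is at most $\delta_0^{1/2}$, and $s\ll\rho$. By reality, $\Phi^{\pm1}$ thus changes imaginary parts by at most $C\delta_0^{1/2}\rho$. Likewise the arguments of $F_\delta$ have imaginary parts at most $C_0\rho$, which fixes the constant $C_0$ in Lemma \ref{smooth}. Hence $V$ is holomorphic and bounded on the strip of width $2\rho$. The constant $C_1$ and the size of $Q_*$ are fixed in the next proof.

Call two clusters \emph{exceptional} if they are singletons whose sites are opposite.

\begin{lem}\label{excise}
Outside a subset of $Q$ of relative measure at most $s^{1/20}$, any two distinct clusters which are not exceptional and have $d(B,B')\le K^2$ satisfy $\sep(B,B')\ge\eta$.
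\end{lem}

\begin{proof}
The constants $C$ in this proof do not depend on $C_1$ or on the size of $Q_*$. We may assume that $\sep(B,B')\le1$ somewhere on $Q$. The diagonal entries of $iD+L$ are $-k\cdot\om+\sigma c\langle j\rangle-bj$, and $N$ is bounded. After a translation there are thus sites $(k,\sigma,j)\in B$ and $(0,\sigma',j')\in B'$ with
\begin{equation}\label{near}
c\,d_1\le C_\om|k|+|b|\,d_2+C,\qquad d_1=\big|\sigma|j|-\sigma'|j'|\big|,\quad d_2=|j-j'| .
\end{equation}
Always $d_2\le d_1+2\min(|j|,|j'|)$. If $\sigma\ne\sigma'$ or $jj'\ge0$, then $d_2\le d_1$. Recall also that $b$, $c-1$ and their derivatives are $O(\delta_0^{1/2})$.

\emph{Case 1: neither cluster is a pair.} If one of them is tangential, $\min(|j|,|j'|)\le C$. If both are singletons with $\sigma=\sigma'$ and $jj'<0$, then $d_2<4C_\om|k|$, since they are not exceptional. So in all cases \eqref{near} gives $d_1+d_2\le C(1+|k|)$. Hence
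\[
\nabla_\om(H_B-H_{B'})=-k+O(1+\delta_0^{1/2}|k|).
\]
There is thus a constant $k_*$ such that for $|k|>k_*$ this difference is monotone on $Q$ in a coordinate direction, with speed at least $1$.

For $|k|\le k_*$, the difference is within $C\delta_0^{1/2}$ of its value for $iD+L_0+N_0$. At $\om_*$ these unperturbed values are nonzero by Theorem \ref{nondeg}, because the sites $(0,\sigma,j)$ and $(0,\sigma,-j)$, $j\ne0$, are opposite when both are normal. By \eqref{asym}, an infinite sequence of such values can only converge to a number $-k\cdot\om_*+d$ with $d\in\Z$ and $(k,d)\ne0$. These numbers are nonzero too. So the values are bounded away from $0$ at $\om_*$. They are uniformly Lipschitz in $\om$, and we choose $Q_*$ so small that they are bounded away from $0$ on $Q_*$. Then nothing has to be removed for $|k|\le k_*$.

\emph{Case 2: at least one cluster is a pair.} Let $\ell$ be the largest diameter of a pair among $B,B'$. By (S4) we may assume that $d(B,B')>C_1\ell$. As $\min(|j|,|j'|)\le\ell$, \eqref{near} gives $|j|+|j'|\le C(|k|+\ell)$. Thus $C_1\ell\le C(|k|+\ell)$. In operator norm,
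\[
\partial_{\om_a}H_B=-k_a+O(\ell+\delta_0^{1/2}|k|),\qquad\partial_{\om_a}H_{B'}=O(\ell+\delta_0^{1/2}|k|).
\]
We fix $C_1$ so large that $\max_a|k_a|$ exceeds the sum of the two errors by at least $1$. By Weyl's inequalities, all differences of ordered eigenvalues of $H_B$ and $H_{B'}$ are then monotone in a coordinate direction, with speed at least $1$.

In both cases the set where $\sep(B,B')<\eta$ has relative measure at most $C\eta/s$. Let $C_2$ be a large constant. Up to translation, there are at most $CK^{2n+2}s^{-3/5}$ choices of $B,B'$ containing a site with $|j|\le C_2s^{-3/5}$. Together they remove relative measure at most $CK^{2n+2}s^{1/10}\le s^{1/20}$.

All other choices consist of two singletons with $|j|,|j'|>C_2s^{-3/5}>K^3$. Then $jj'>0$, and \eqref{near} forces $\sigma=\sigma'$. For one choice of sign, (S3) gives
\[
\sep(B,B')\ge|k\cdot\om+c_\pm(j-j')|-Cs^{3/5}/C_2\ge s^{3/5}/2\ge\eta .\qedhere
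\]
\end{proof}

The next lemma absorbs the exceptional resonances into the partition.

\begin{lem}\label{join}
All of $Q$, except for a set of relative measure at most $s^{1/30}$, is covered by disjoint cubes $\hat Q\subset Q$ of side $\hat s$ with the following properties.
\begin{enumerate}
\item[(i)] $|k\cdot\om+c_\pm j|\ge2\hat s^{3/5}$ on $\hat Q$ for $0<|k|+|j|\le\hat K^2$.
\item[(ii)] For each $\hat Q$ there is a new partition, obtained by joining singletons into pairs with $\ell(B)\le K$ and $C^{-1}\le|j/j'|\le C$. Let $B\ne B'$ be clusters of the new partition with $d(B,B')\le K$, or with $d(B,B')\le K^2/4$ if one of them is a pair. Then
\begin{equation}\label{sep}
\sep(B,B')\ge\eta/4\quad\text{on the complex $2\hat s$-neighborhood of }\hat Q .
\end{equation}
This remains true if $c_\pm$ and $N$ are changed by at most $\delta^{1/2}$, with $N$ block diagonal for the new partition.
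\end{enumerate}
\end{lem}

\begin{proof}
Remove the set of Lemma \ref{excise}. Remove also the sets where $|k\cdot\om+c_\pm j|<3\hat s^{3/5}$, for $0<|k|+|j|\le\hat K^2$. Such a set is empty unless $k\ne0$ and $|j|\le C|k|$. In that case the function is monotone in a coordinate direction with speed at least $1/2$, so the set has relative measure at most $C\hat s^{3/5}/s=Cs^{1/20}$. Subdivide $Q$, up to a boundary layer, into cubes of side $\hat s$. Keep those which contain a point $\om'$ that has not been removed. This gives the measure estimate and (i).

Now evaluate at $\om'$. Join two exceptional singletons if their distance is at most $K$ and their separation is less than $\eta/3$. The comparability of $|j|$ and $|j'|$ follows from \eqref{near}, since $C_\om|k|\le d_2/4$ and $d_2=|j|+|j'|$.

No site has two partners. Indeed, two partners of one site would have indices $j$ of the same sign, so they would not be exceptional. Yet they would have distance at most $2K$ and separation less than $\eta$.

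Let $B$ be a new pair, and let $B'\not\subset B$ be an old cluster within distance $K^2/2$ of it. The two sites of $B$ have indices of opposite signs, so at least one of them is not exceptional with $B'$. Since $N$ is still diagonal on $B$, it follows that $\sep(B,B')\ge2\eta/3$. Every new cluster is a union of old ones. So all the clusters in (ii) satisfy $\sep(B,B')\ge\eta/3$ at $\om'$.

Finally, let $\om$ vary and change $c_\pm$ and $N$ as allowed. If $d_1>K^3$ for two sites of $B$ and $B'$, the separation stays above $1$. Otherwise, after subtraction of a common scalar, $H_B$ and $H_{B'}$ move by at most $CK^3(\hat s+\delta^{1/2})=o(\eta)$. They are Hermitian at $\om'$, so their spectra stay within this distance of the spectra at $\om'$. This proves \eqref{sep}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first carry out the inductive step and then pass to the limit.

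\begin{prop}\label{step}
If $\iota$ is small enough, depending only on $n$, and $\eps$ is small enough, then a state of level $\nu$ on $Q$ gives a state of level $\nu+1$ on each cube $\hat Q$ of Lemma \ref{join}, with the partition of that lemma. The data change by at most $\delta^{2/3}$ in the norms of {\rm(S1)} at level $\nu+1$.
\end{prop}

\begin{proof}
We work on the complex $2\hat s$-neighborhood of $\hat Q$, with the new partition. We write $\OO(\gamma)$ for a quantity whose norm at width $\vartheta\rho$ is at most $Cs^{-\mathsf n}\gamma$, where $\vartheta>0$ and $\mathsf n$ depend only on $n$. For functions the norm is the supremum on the strip, and for operator families it is $\|\cdot\|_{\vartheta\rho}$.

Since $\rho^{-1},K\le s^{-1}$, such bounds for functions are preserved by differentiation in $(\ph,x)$, by $\Lambda^{\pm1/2}$, by composition with $\Phi^{\pm1}$, by passing between supremum norms and weighted $\ell^1$ norms, and by $M^{\pm1}$. The part of an $\OO(1)$ function or matrix at distance more than $K/2$ from the origin or the diagonal is $\OO(\delta^2)$, because $e^{-\vartheta/\rho}\le\delta^2$ for any fixed $\vartheta$. Only a fixed number of these operations will be used. By (S2), $\mathcal L-\tilde{\mathcal L}$ is a differential operator with coefficients $\OO(\delta)$.

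\medskip\noindent\emph{Step 1: the tangential block.}
Differentiating $E=E(U)$ in $\ph$ and $\om$ gives
\[
\mathcal L(t\partial_{\ph_a}U+\partial_{\om_a}U)=t\partial_{\ph_a}E+\partial_{\om_a}E .
\]
Both derivatives of $E$ are $\OO(\delta)$ by Cauchy's estimate. Write
\[
M^{-1}\mathsf Z\mathsf T^{-1}(t\partial_{\ph_a}U+\partial_{\om_a}U)=tv_a+v_a',\qquad v_a=M^{-1}\mathsf Z\mathsf T^{-1}\partial_{\ph_a}U .
\]
Then $v_a,v_a'=\OO(1)$. By \eqref{inter}, Lemma \ref{conformal} and (S2),
\begin{equation}\label{jordan}
\mathcal Nv_a=\OO(\delta),\qquad\mathcal Nv_a'=-iv_a+\OO(\delta).
\end{equation}
Let $A=\mathcal N_{T_0}$. Let $\bV,\bV'$ be the $2n\times n$ matrices formed by the $T_0$-components of the $v_a$ and the $v_a'$. By (S1), the square matrix $(\bV,\bV')$ is within $C\delta_0^{1/2}$ of the one in Proposition \ref{frame}, so it is boundedly invertible. From \eqref{jordan},
\begin{equation}\label{nil}
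A\bV=\OO(\delta),\qquad A\bV'=-i\bV+\OO(\delta),\qquad\text{hence}\quad A^2=\OO(\delta).
\end{equation}
As $\Gamma A$ is Hermitian, $\bV^*\Gamma\bV=i(A\bV)^*\Gamma\bV'+\OO(\delta)=\OO(\delta)$. The full Gram matrix of $(\bV,\bV')$ is boundedly invertible, and therefore so is $\bV^*\Gamma\bV'$.

By \eqref{nil} the eigenvalues of $A$, and of any $\OO(\delta)$ perturbation of $A$, are $\OO(\delta^{1/2})$. For small $\iota$ this is $o(\eta)$. Since $\mathcal N_{T_k}=-k\cdot\om+A$, \eqref{sep} shows that the spectra of the actual blocks $\mathcal N_B$ and $\mathcal N_{B'}$ are at least $\eta/5$ apart.

\medskip\noindent\emph{Step 2: correction of the torus.}
Let $B\ne T_0$ and $d(B,T_0)\le K$. By Step 1 the eigenvalues of $\mathcal N_B$ have modulus at least $\eta/5$. Conjugate $\mathcal N_B$ by the weights $e^{\vartheta\rho(|k|+|j|)}$. Its off-diagonal entries are then bounded by $\|N\|_\rho$, and its diagonal entries by $CK$. Its size is at most $2n$. By Cramer's rule, $\mathcal N_B^{-1}$ is $\OO(1)$ in the weighted norm. In particular, by \eqref{jordan}, the part of $v_a$ outside $T_0$ is $\OO(\delta)$.

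Put $f=-c^{-1}M^{-1}\Gamma\mathsf P^*\mathsf T^tE=\OO(\delta)$. By $M^{-1}=\Gamma M^*\Gamma$, $\mathsf{PZ}=1$ and \eqref{noether},
\[
\int_{\T^{n+1}}\Gamma f\cdot\overline{v_a}=-c^{-1}\int_{\T^{n+1}}E\,\partial_{\ph_a}U=0 .
\]
Hence $\bV^*\Gamma f_{T_0}=\OO(\delta^2)$. If we write $f_{T_0}=\bV\mathbf x+\bV'\mathbf x'$, Step 1 gives $\mathbf x=\OO(\delta)$ and $\mathbf x'=\OO(\delta^2)$. Define $w_{T_0}=i\bV'\mathbf x$. Define $w_B=\mathcal N_B^{-1}f_B$ for the other clusters within distance $K$ of $T_0$, and $w=0$ elsewhere. Then $w=\OO(\delta)$ and $\mathcal Nw=f+\OO(\delta^2)$. By \eqref{inter} and \eqref{V}, the function $\dot U=\mathsf{TP}Mw$ satisfies
\[
\mathsf T^t\tilde{\mathcal L}\dot U=c\,\mathsf Z^*\Gamma M(\mathcal N+R)w=-\mathsf T^tE+\OO(\delta^2).
\]
So $\mathcal L\dot U=-E+\OO(\delta^2)$. As $\mathcal L$ and $E$ are real, we may replace $\dot U$ by the holomorphic continuation of its real part. By Taylor's formula, $\hat U=U+\dot U$ satisfies $E(\hat U)=\OO(\delta^2)$.

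\medskip\noindent\emph{Step 3: correction of the null coordinates.}
The characteristic speeds of $\hat U$ are $\tilde a_\pm+r_\pm$ with $r_\pm=\OO(\delta)$. Suppose we add $\dot\chi_\pm$ to $\chi_\pm$ and $\dot c_\pm$ to $c_\pm$. The new error in the speeds, multiplied by $1+\partial_x(\chi_\pm+\dot\chi_\pm)$, is then
\begin{equation}\label{speed}
r_\pm(1+\partial_x\chi_\pm)+X_\pm\dot\chi_\pm-\dot c_\pm+r_\pm\partial_x\dot\chi_\pm .
\end{equation}
Choose the constants $\dot c_\pm=\OO(\delta)$ so that the functions
\[
f_\pm=\big[g_\pm^{-1}\big(\dot c_\pm-r_\pm(1+\partial_x\chi_\pm)\big)\big]\circ\Phi^{-1}
\]
have mean zero. Let $\Pi$ be the Fourier truncation to $|k|+|j|\le K$. Condition (S3) holds on our complex neighborhood with $s^{3/5}/2$ in place of $s^{3/5}$. So $\dot\chi_\pm=(D_\pm^{-1}\Pi f_\pm)\circ\Phi$ is well defined, real and $\OO(\delta)$. By Lemma \ref{conformal}, \eqref{speed} is then $\OO(\delta^2)$. This defines $\hat\chi_\pm$ and $\hat c_\pm$.

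\medskip\noindent\emph{Step 4: correction of the Floquet basis.}
Steps 2 and 3 change the potential \eqref{V} by $\OO(\delta)$. Hence $\hat{\mathcal K}=\mathcal K+(\hat L-L)+\OO(\delta)$. The operator $\hat L-L$ is unbounded, and we need its commutator with $M$. By the definition of the norm, $[D,M]$ and $[\partial_x,M]$ are $\OO(1)$. The identity $\mathcal KM=M(\mathcal N+R)$ then shows that $[L,M]=\OO(1)$, and hence that $[\Gamma\Lambda,M]=\OO(1)$. Thus $[\hat L-L,M]=\OO(\delta)$, and
\[
M^{-1}\hat{\mathcal K}M=\mathcal N'+R',\qquad\mathcal N'=iD+\hat L+N,\qquad R'=\OO(\delta),
\]
with $\Gamma R'$ Hermitian. For $B\ne B'$ with $d(B,B')\le K$, define $\mathsf X_{BB'}$ by
\begin{equation}\label{hom}
\mathcal N'_B\mathsf X_{BB'}-\mathsf X_{BB'}\mathcal N'_{B'}=-R'_{BB'} .
\end{equation}
Let all other blocks of $\mathsf X$ be zero.

By Lemma \ref{join} and Step 1, the linear map on the left of \eqref{hom} has eigenvalues of modulus at least $\eta/5$. For two singletons it is a scalar. In all other cases the indices $j$ involved are $O(K)$, so its diagonal entries are $O(K)$. Conjugate this map by the weights $e^{\vartheta\rho|\bp-\bp'|}\langle j\rangle^{1/2}\langle j'\rangle^{1/2}$. By the triangle inequality, its off-diagonal entries are then bounded by $\|N\|_\rho$. Its size is at most $4n^2$. By Cramer's rule, all weighted entries of $\mathsf X$ are $\OO(\delta)$. They vanish for $|\bp-\bp'|>3K$, so $\mathsf X=\OO(\delta)$. By uniqueness in \eqref{hom}, $\mathsf X$ is translation invariant and $\Gamma\mathsf X$ is skew Hermitian.

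Let $R'_{\rm diag}$ be the block diagonal part of $R'$. Then $[\mathcal N',\mathsf X]+R'=R'_{\rm diag}+\OO(\delta^2)$, and in particular $[\mathcal N',\mathsf X]=\OO(\delta)$. Put $\hat M=Me^{\mathsf X}$ and $\hat N=N+R'_{\rm diag}$. These have the required symmetries. The formula $e^{-\mathsf X}\mathcal N'e^{\mathsf X}=\mathcal N'+\int_0^1e^{-t\mathsf X}[\mathcal N',\mathsf X]e^{t\mathsf X}dt$ gives
\[
\hat M^{-1}\hat{\mathcal K}\hat M=iD+\hat L+\hat N+\OO(\delta^2).
\]

\medskip\noindent\emph{Step 5: the new state.}
Since $\hat\rho/\rho\to0$, all the above estimates hold at width $4\hat\rho$. On this strip we now replace $F_\delta$ by $F_{\hat\delta}$. By Lemma \ref{smooth}, the three errors in (S2) change by at most $C\hat\rho^{-n-1}\delta^2$. Derivatives in $\om$ of the corrections cost powers of $\hat s^{-1}=s^{-7/4}$ on the $\hat s$-neighborhood of $\hat Q$. So there is $\mathsf n$, depending only on $n$, such that the increments in (S1) are at most $Cs^{-\mathsf n}\delta$ and the new errors are at most $Cs^{-\mathsf n}\delta^2$.

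We take $\mathsf n$ at least as large as all exponents used above, and fix $\iota$ with $\iota(\mathsf n+2)<1/8$. Then (S1) and (S2) hold at level $\nu+1$. Condition (S3) follows from Lemma \ref{join}(i). Condition (S4) follows from Lemma \ref{join}(ii), because $C_1K\le K^2/4$ and $\hat\eta\le\eta/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $h_*$ and $Q_*$ as above. Subdivide $Q_*$, up to a boundary layer, into cubes of side $s_0$. Discard those on which (S3) fails for $c_\pm=\pm1$. This removes measure at most $CK_0^{2n+2}s_0^{3/5}$. On the other cubes take the data $(U_0,0,\pm1,M_0,N_0)$ and the partition without pairs. By Proposition \ref{frame}, the errors in (S2) are at most $C\rho_0^{-n-1}|\eps|\le\delta_0$. So these are states of level $0$, and we can iterate Proposition \ref{step}.

Let $Q_\eps$ be the set of $\om$ that lie in a cube of every level. By Lemma \ref{join},
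\[
|Q_*\setminus Q_\eps|\le C\sum_\nu s_\nu^{1/30}\to0\qquad\text{as }\eps\to0 .
\]
Let $\om\in Q_\eps$. By Cauchy's estimate, the increments of $U$ and $\chi_\pm$ are bounded in $C^r$ by $C_r\delta_\nu^{2/3}\rho_{\nu+1}^{-r}\le C_r'\delta_\nu^{1/2}$. So these functions converge in $C^\infty$. The limit $U_\eps$ satisfies
\[
E(U_\eps)=0,\qquad\|U_\eps-U_0\|_{C^r}\le C_r|\eps|^{1/4}.
\]
In particular, $U_\eps$ does not see the cutoff of $F$. By (S3), the components of $\om$ are rationally independent. At $\om_*$ the map $\ph\mapsto(U_0,DU_0)(\ph,\cdot)$ is an embedding, by uniqueness for the Cauchy problem, density of the orbits and \eqref{noperiod}. Embeddings of $\T^n$ form a $C^1$-open set, so the same holds for $U_\eps$ if $Q_*$ and $\eps$ are small.

We turn to stability. The families $M-1$, $[D,M]$ and $N$ converge in $\|\cdot\|_0$. In the limit $\tilde{\mathcal L}=\mathcal L$ and $R=0$, and \eqref{nil} holds without errors. Thus $A^2=0$ and $A$ has rank $n$. In the coordinates $(t+\tau,x+\xi)$, the map $M^{-1}\mathsf Z\mathsf T^{-1}$ transforms the linearized equation into
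\[
\dot w=i\big(L+N(\ph+\om t)\big)w .
\]
The energy norm is equivalent to the $H^{1/2}$ norm of $w$. The limit $N$ is block diagonal for the limit partition, in which every normal mode has at most one partner. So the system splits into the tangential system $\dot w=iAw$ and systems of size one or two with Hermitian coefficients. The latter preserve the Euclidean norm, and partners have comparable $|j|$. Hence the normal part of $w$ stays bounded in $H^{1/2}$. The tangential part is $(1+itA)w(0)$.

This proves (iii) on the level sets of $t+\tau$. These are uniformly spacelike and lie at bounded distance from the corresponding level sets of $t$. The standard energy inequality therefore transfers (iii) to the latter.

Finally, by Theorem \ref{nondeg} almost every point of $\Xi$ can serve as $h_*$. For each $i\ge1$, finitely many of the corresponding neighborhoods cover $\Xi$ up to measure $1/i$. Hence there is $\eps_i>0$ such that for $|\eps|\le\eps_i$ we have tori for all $h\in\Xi$ outside a set of measure $2/i$, with $\|U_\eps-U_0\|_{C^i}\le1/i$. We may assume that $\eps_i\downarrow0$. Using the $i$th cover for $\eps_{i+1}<|\eps|\le\eps_i$ defines $\Xi_\eps$ and completes the proof.
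\end{proof}

\appendix
\section{Appendix: Analytic approximation}\label{app}

We record the form of analytic smoothing used in Sections \ref{small} and \ref{proof}.

\begin{lem}\label{smooth}
Let $F\in C_c^\infty(\T\times\R^3,\R)$ and $C_0\ge1$. For $0<\delta<1$ there are $\rho(\delta)>0$ and real entire functions $F_\delta$, periodic in $x$, with the following properties as $\delta\to0$, where $\hat\delta=\delta^{7/4}$.
\begin{enumerate}
\item[(i)] $\rho(\delta)=\delta^{o(1)}$, $\rho(\delta)\le e^{-\sqrt{|\log\delta|}}$, and $\rho(\hat\delta)/\rho(\delta)\to0$.
\item[(ii)] $F_\delta\to F$ in $C^\infty$. Each derivative of $F_\delta$ is bounded on the strip of width $C_0\rho(\delta)$, uniformly in $\delta$.
\item[(iii)] $F_\delta-F_{\hat\delta}$ and its derivatives of order at most $8$ are bounded by $\delta^2$ on the strip of width $C_0\rho(\hat\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
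The Fourier transform $\widehat F$ on $\Z\times\R^3$ decays rapidly. So the nondecreasing function
\[
\gamma(r)=e^{2C_0}\int_{|\xi|\ge1/r}(1+|\xi|)^8|\widehat F(\xi)|\,d\xi
\]
vanishes to infinite order at $0$. Let $r(\delta)$ be half the supremum of the $r\le1$ with $\gamma(r)\le\delta^2$. This function is nondecreasing and equals $\delta^{o(1)}$. Put $\rho(\delta)=r(\delta)e^{-\sqrt{|\log\delta|}}$. Then (i) holds.

Let $0\le\phi\le1$ be a smooth even function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Define $\widehat{F_\delta}(\xi)=\phi(\rho(\delta)\xi)\widehat F(\xi)$. On the strips in question, the exponentials in the inversion formula are bounded by $e^{2C_0}$. This gives (ii). It also gives (iii), because the transform of $F_\delta-F_{\hat\delta}$ is supported in $1/\rho(\delta)\le|\xi|\le2/\rho(\hat\delta)$.
\end{proof}

\end{document}
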